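# Topological Anosov flows in dimension three are smoothable, uniquely up to deformation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every topological Anosov flow on a closed 3-manifold is orbit equivalent to a smooth Anosov flow. We also prove that two smooth Anosov flows related by an orbit equivalence isotopic to the identity are joined by a path of Anosov flows. Both statements were known only for transitive flows.

## 1. Introduction

Let $M$ be a closed connected smooth 3-manifold with a Riemannian distance $d$. No orientability is assumed. A continuous flow $\varphi$ on $M$ without fixed points is *topologically Anosov* if the following hold (compare [BI, §2.2]).

* **(A1)** There are two topologically transverse $C^0$ foliations $\mathcal F^s,\mathcal F^u$ of codimension one with $\varphi$-invariant leaves.
* **(A2)** If $q\in\mathcal F^s(p)$, then $d(\varphi^tp,\varphi^{h(t)}q)\to0$ as $t\to+\infty$ for some increasing homeomorphism $h$ of $\mathbb R$. The same holds for $\mathcal F^u$ as $t\to-\infty$.
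* **(A3)** There is $\delta_*>0$ with this property. If $p,q$ lie in a common leaf and $d(\varphi^tp,\varphi^{h(t)}q)<\delta_*$ for all $t$, where $h$ is an increasing homeomorphism fixing $0$, then $q$ lies on the orbit of $p$.

We use (A2) and (A3) only through the one-sided expansivity (E) of Section 2, which other definitions take as an axiom. An *orbit equivalence* is a homeomorphism sending oriented orbits to oriented orbits.

**Theorem A.** *Every topological Anosov flow on $M$ is orbit equivalent, by a homeomorphism isotopic to the identity, to the flow of a $C^\infty$ Anosov vector field.*

**Theorem B.** *Let $g$ be an orbit equivalence from $X_0$ to $X_1$, where $X_0,X_1$ are $C^\infty$ Anosov vector fields on $M$. For every diffeomorphism $F$ topologically isotopic to $g$, the fields $F_*X_0$ and $X_1$ are joined by a path of $C^\infty$ Anosov vector fields.*

Together with structural stability, these give:

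**Corollary C.** *The path components of the space of smooth Anosov vector fields on $M$ correspond bijectively to topological Anosov flows on $M$ modulo orbit equivalences isotopic to the identity.*

### Previous results

Theorem A answers Question 1.1 of Shannon [Sh], whose affirmative answer was conjectured by Bonatti and Wilkinson [BW]. Shannon proved the transitive case using Birkhoff sections, which non-transitive flows do not have. Béguin and Iakovoglou [BI] record the non-transitive case as open in July 2026. For that reason they state their realization theorem for Markovian actions only for topological flows. Theorem A makes those flows smooth.

Theorem B concerns Question 1 of Potrie [Po] and answers Question 2 of Bowden and Massoni [BM]. Gu and Shi [GS] proved the transitive case, and also found the homotopy type of the components in that case. For oriented flows, Bowden and Massoni obtained a path of *projectively* Anosov flows.

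Potrie asks about equivalences *homotopic* to the identity. A manifold carrying a non-transitive Anosov flow is $P^2$-irreducible and sufficiently large, by [Br] if it is orientable and because $b_1>0$ otherwise. Homotopic homeomorphisms of it are therefore isotopic [Wa, Hat]. Thus Theorem B and [GS] answer his question completely in dimension three.

The new content is the non-transitive case of both theorems. The proofs do not use the transitive case. Flows with singular orbits are not treated.

### Method

We use expanding forms, as in Hozoori's work on bi-contact plugs [Ho]. He keeps the flow fixed and certifies hyperbolicity by differential inequalities on 1-forms, such as $\mathcal L_X\alpha=r\alpha$ with $r>0$. The forms are built near the hyperbolic core, extended across the transit region, and stretched there until the inequalities hold.

A topological flow has no smooth core. We therefore solve $\mathcal L_X\alpha=r\alpha$ with $\alpha$ a *measure* transverse to $\mathcal F^s$. The rate $r$ is tuned separately on each attractor and made large in the transit region. This forces $\alpha$ to have full support, and its primitives become $C^1$ coordinates.

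The use of transverse measures as coordinates for smooth transitive systems is due to Cawley [Ca] and Asaoka [As], building on Margulis. It is also the main tool of [GS]. We construct the measures by Patterson's method [Pa]. Section 3 adapts the chain construction of Frink, used for expansive homeomorphisms by Fried and Fathi [Fa].

### Quoted results

* **(Q1)** A nonsingular $C^1$ vector field on a closed manifold is Anosov if its induced flow on the normal bundle is hyperbolic [Do]. Anosov vector fields form a $C^1$-open set, and nearby ones are orbit equivalent by homeomorphisms close to the identity [FH].
* **(Q2)** A $C^1$ manifold has a compatible smooth structure (Whitney). Sufficiently close homeomorphisms of a closed manifold are isotopic [EK]. Homeomorphisms of closed smooth 3-manifolds can be approximated by diffeomorphisms [Mu], and topologically isotopic diffeomorphisms are smoothly isotopic [Ce].
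* **(Q3)** For a smooth Anosov flow on a closed 3-manifold, the weak foliations are $C^1$ and the invariant bundles are Hölder [Has]. The basins of the attractors have full volume [BR]. This is used only for Theorem B.

Throughout, $S_tr(p)=\int_0^t r(\varphi^up)\,du$.

## 2. Local structure

A *box* is an open set with coordinates $(x,y,t)$, ranging over a product of intervals, in which $\varphi$ translates $t$. Its stable plaques are the sets $\{x=\text{const}\}$ and its unstable plaques are the sets $\{y=\text{const}\}$. By (A1), every point has arbitrarily small box neighborhoods.

Fix a finite cover by boxes with time coordinates $t_i$, and a subordinate partition of unity $\chi_i$. For $d(p,q)$ less than a small constant, put
$$\theta(p,q)=\sum_i\chi_i(p)\,\big(t_i(q)-t_i(p)\big),\qquad \Sigma_p=\{q:\theta(p,q)=0\},\qquad \pi_p(q)=\varphi^{-\theta(p,q)}q .$$
We have $\theta(p,\varphi^tq)=\theta(p,q)+t$ for small $t$. So near $p$, the set $\Sigma_p$ is a cross-section depending continuously on $p$, and $\pi_p$ is the projection to it along the flow.

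The set $\{(t,t'):\varphi^{t'}q\in\Sigma_{\varphi^tp}\}$ is locally the graph of a continuous function $t'=h(t)$. Hence each of its components is such a graph over an interval. For $q\in\Sigma_p$, the component through $(0,0)$ defines the *transport* $q(t)=\varphi^{h(t)}q$ of $q$ along the orbit of $p$. Transport is a continuous local flow on pairs $(p,q)$. A pair is *$\varepsilon$-close* at time $t$ if $d(\varphi^tp,q(t))\le\varepsilon$.

On the diagonal, $h(t)=t$. So for small $\delta$, transport continues as long as the pair is $\delta$-close, and at such times
$$|h(t+u)-h(t)-u|\le\omega(\delta)\le\tfrac12\qquad(|u|\le1),\tag{1}$$
where $\omega(\delta)\to0$ as $\delta\to0$. In particular $h$ is uniformly close to its increasing piecewise linear interpolation at the integers, which can be used in (A3).

A pair is *stable* if $q$ is on the stable plaque of $p$. This condition is closed and is preserved by transport. Unstable pairs are defined in the same way.

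**Lemma 1.** *For every sufficiently small $\delta>0$ and every $\varepsilon>0$, there are $\eta,T>0$ such that:*

*(a) Stable pairs with $d(p,q)\le\eta$ are $\varepsilon$-close for all $t\ge0$, and their distance tends to $0$ uniformly as $t\to\infty$. The same holds for unstable pairs in negative time.*

*(b) Every pair that is $\delta$-close on $[-T,T]$ has $d(p,q)<\varepsilon$.*

*Proof.* We first prove, for small $\delta$:

> **(E)** A stable pair that is $\delta$-close for all $t\le0$ has $p=q$.

Suppose $p\ne q$. Let $J$ be the arc from $p$ to $q$ in the intersection of $\Sigma_p$ with the stable plaque. Its backward transports all have small diameter. Hence any two points of $J$ stay $\delta_*$-close in the past, after reparametrization.

For $w\in J$ choose $h_w$ as in (A2). An orbit meets $J$ in a countable set. So there are an integer $T$ and uncountably many $w\in J$, on distinct orbits, with $h_w(T)>1$ and $d(\varphi^tp,\varphi^{h_w(t)}w)<\delta_*/2$ for $t\ge T$. The uncountable set of pairs $(w,h_w(T))$ has a non-isolated point. Take this point and a sufficiently close second one, $(w',h_{w'}(T))$.

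Then $w$ and $w'$ also stay $\delta_*$-close in the future: reparametrize linearly on $[0,h_w(T)]$, and by $h_{w'}\circ h_w^{-1}$ afterwards. This contradicts (A3) and proves (E).

By (E) and compactness, for each $\varepsilon$ there is $T(\varepsilon)$ such that a stable pair which is $\delta$-close on $[-T(\varepsilon),0]$ has $d(p,q)<\varepsilon$. Assume $\varepsilon\le\delta$. Choose $\eta$ so that pairs with $d(p,q)\le\eta$ have distance less than $\varepsilon$ on $[0,T(\varepsilon)]$. For such a stable pair there can be no first time at which the distance reaches $\varepsilon$. Its distance is then less than $\varepsilon'$ after time $T(\varepsilon')$, for every $\varepsilon'>0$. The unstable case is symmetric. This proves (a).

For a general pair, let $q^s\in\Sigma_p$ lie on the stable plaque of $p$ and the unstable plaque of $q$. Define $q^u$ symmetrically. These operations are continuous and commute with transport. After decreasing $\delta$, property (E) and its unstable version show that a pair which is $\delta$-close for all time has $q^s=q^u=p$. Hence $q=p$, and compactness gives (b). ∎

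We fix $\delta$ so small that the following also holds. If $q,q'\in\Sigma_p$ are within $\delta$ of $p$, then $\pi_q(q')$ is defined, and equals $q$ only when $q'=q$. By compactness:

> **(S)** For such triples, $d(q,\pi_qq')$ is small if and only if $d(q,q')$ is small, uniformly.

## 3. Functions with controlled distortion

A continuous function $r:M\to\mathbb R$ is *tame* if there is a continuous function $c_r(p,q)$, defined for nearby points on a common stable plaque, such that
$$c_r(p,q)+c_r(q,w)=c_r(p,w),\qquad c_r(p,\varphi^tp)=S_tr(p)\quad\text{for small }t.$$
It is *bi-tame* if it is also tame for the reversed flow. Both classes are vector spaces.

Summing over a fine subdivision defines $c_r(\gamma)$ for every path $\gamma$ in a stable leaf. This number is invariant under leafwise homotopy with fixed endpoints. If $\gamma$ runs from $p$ to $q$, it follows that
$$c_r(\varphi^t\gamma)-c_r(\gamma)=S_tr(q)-S_tr(p).\tag{2}$$

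For a continuous flow, even the constant function $1$ need not be tame. The next proposition replaces the supply of Hölder functions.

**Proposition 2.** *For every $z_0\in M$ and every neighborhood $U$ of $z_0$, there is a bi-tame $r\ge0$ supported in $U$ with $r(z_0)>0$.*

*Proof.* **Step 1: how long two orbits stay together.** Choose $\varepsilon_0<\delta/2$ so that $d(p,q)<\varepsilon_0$ implies $d(p,\pi_pq)\le\delta$ and $|\theta(p,q)|\le1$. If $d(p,q)<\varepsilon_0$, let $C(p,q)$ be the component of $(0,0)$ in
$$\{(t,t'):d(\varphi^tp,\varphi^{t'}q)<\varepsilon_0\},$$
and put
$$n(p,q)=\min\Big\{\sup_{C(p,q)}(t+t'),\ \sup_{C(p,q)}(-t-t')\Big\}\in(0,\infty].$$
Otherwise put $n(p,q)=0$. The function $n$ is symmetric and has three properties.

* **(N1)** If $(t,t')\in C(p,q)$, then $n(\varphi^tp,\varphi^{t'}q)\ge n(p,q)-|t+t'|$.
* **(N2)** $n(p,q)\to\infty$ as $d(p,q)\to0$.
* **(N3)** For $q,q'\in\Sigma_p$ within $\delta$ of $p$, we have $d(q,q')\to0$ uniformly as $n(q,q')\to\infty$.

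The first two are immediate. For (N3), the map $(t,t')\mapsto(t,t'-\theta(\varphi^tq,\varphi^{t'}q'))$ sends the connected set $C(q,q')$ into a single transport graph. So $(q,\pi_qq')$ is $\delta$-close at every time $t$ occurring in $C(q,q')$. By (1), these times cover $[-T,T]$ once $n(q,q')$ is large. Now apply Lemma 1(b) and (S).

**Step 2: chains.** Choose $\varepsilon<\delta/4$ so that the closed $\varepsilon$-ball about $z_0$ lies in $U$. Require also that, in (S), $d(q,q')\ge\delta/2$ implies $d(q,\pi_qq')\ge\varepsilon$. Let $T$ be given by Lemma 1(b).

An *escape* is a sequence $q_0,\dots,q_m$ in $\Sigma_{q_0}$ with $d(q_0,q_i)<\varepsilon$ for $i<m$ and $d(q_0,q_m)\ge\varepsilon$. Its *links* are its pairs of consecutive points.

*Claim.* There are $n_0,L>0$ with the following property. If all links of an escape have $n\ge n_0$, then two disjoint sets of its links can be moved along the flow to form two escapes, with $n$ decreasing by at most $L$ on each link.

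All points of such an escape are within $\varepsilon+\varepsilon_0<\delta$ of $q_0$. By (N3), taking $n_0$ large makes all links as short as we please. Transport the $q_i$ along the orbit of $q_0$. By the choice of $T$, there is a time $t_*\in[-T,T]$ at which $\max_i d(\varphi^{t_*}q_0,q_i(t_*))=\delta$. Take $|t_*|$ minimal. By uniform continuity, the links stay as short as we please up to this time.

Write $q_i'=q_i(t_*)$. Let $l$ realize the maximum, and let $j$ be the first index with $d(q_0',q_j')\ge\varepsilon$. Then $d(q'_0,q'_j)<2\varepsilon$, so $j<l$ and $d(q_j',q_l')\ge\delta/2$.

The first escape is $q_0',\dots,q_j'$. For the second, slide $q_l',q_{l-1}',\dots,q_j'$ into $\Sigma_{q_l'}$, and stop at the first point at distance at least $\varepsilon$ from $q_l'$. Such a point exists by the choice of $\varepsilon$. During these motions the links stay shorter than $\varepsilon_0$, and all flow times are bounded in terms of $T$. So (N1) proves the claim.

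Put $\vartheta=2^{-1/L}$, and define the *cost* of a sequence to be $\sum_i\vartheta^{\,n(q_i,q_{i+1})}$. We show by induction on the number of links that every escape costs at least $\vartheta^{n_0}$. This is clear if some link has $n<n_0$. Otherwise the claim gives two shorter escapes whose total cost is at most twice the original cost, and the bound follows.

**Step 3: the function.** For $z\in\Sigma_{z_0}$, let $\rho(z)$ be the infimal cost of a sequence in $\Sigma_{z_0}$ from $z$ to a point at distance at least $\varepsilon$ from $z_0$. Then $\rho$ vanishes outside the $\varepsilon$-ball, $\rho(z_0)\ge\vartheta^{n_0}$, and
$$|\rho(z)-\rho(z')|\le\vartheta^{\,n(z,z')}.$$
By (N2), $\rho$ is continuous. Choose a continuous $\beta\ge0$ with very small support, $\beta(0)>0$ and $\int\beta=1$. Put $r(\varphi^tz)=\rho(z)\beta(t)$ in a thin flow box over $\Sigma_{z_0}$, and $r=0$ elsewhere.

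Let $p,q$ be sufficiently close points on a stable plaque. Write $\varphi^{h(t)}q$ for the transport of $\pi_pq$. We claim that
$$c_r(p,q)=\lim_{t\to\infty}\big(S_tr(p)-S_{h(t)}r(q)\big)$$
converges uniformly.

By Lemma 1(a), the passages of the two orbits through the support of $r$ are paired for large times. Suppose paired passages cross $\Sigma_{z_0}$ at $z=\varphi^tp$ and $z'=\varphi^{t'}q$. They contribute $\rho(z)-\rho(z')$. The set $C(p,q)$ contains $(t,t')$ and the whole forward transport graph, so $n(z,z')\ge t+t'\ge t$. The contribution is therefore at most $\vartheta^t$ in absolute value. There are boundedly many passages per unit time. An unfinished passage contributes $o(1)$, uniformly, because the two orbits approach each other. This proves the claim.

Hence $c_r$ is continuous, and clearly $c_r(p,\varphi^tp)=S_tr(p)$. For a third point $w$, its transports along the orbits of $p$ and of $q$ differ, at corresponding times, by a flow time tending to zero. This gives additivity. So $r$ is tame, and the same argument applies in reversed time. ∎

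### Strong foliations

A finite sum of these functions gives a bi-tame $r_0>0$. Reparametrize $\varphi$ using $S_tr_0$ as the new time. Thus **we assume from now on that the constant function $1$ is bi-tame.**

In a box, the value of $c_1$ along a plaque from $(x,0,0)$ to $(x,y,t)$ has the form $t+v(x,y)$ with $v$ continuous. Its level sets in the stable plaques define a one-dimensional foliation $W^s$. The leaves are locally graphs over $y$, and $W^s$ is $\varphi$-invariant by (2). Symmetrically we obtain $W^u$ inside $\mathcal F^u$. We call arcs in their leaves *s-arcs* and *u-arcs*.

If $p,q$ are joined by a short s-arc, then $c_1(\varphi^tp,\varphi^{h(t)}q)=h(t)-t$. By Lemma 1(a), this tends to $0$ uniformly. Hence so does $d(\varphi^tp,\varphi^tq)$.

Let $W^u_\varepsilon(p)$ be the component containing $p$ of the part of $W^u(p)$ in the open $\varepsilon$-ball about $p$. Fix a small $\eta>0$. For every $\varepsilon>0$ and all large $t$, uniformly in $p$, we then have
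$$\varphi^{-t}W^u_\eta(p)\subset W^u_\varepsilon(\varphi^{-t}p).\tag{3}$$
The corresponding statement holds for $W^s$ in forward time.

If $\gamma$ is an s-arc from $p$ to $q$, then (2) gives
$$c_r(\gamma)=\int_0^\infty\big(r(\varphi^tp)-r(\varphi^tq)\big)\,dt.\tag{4}$$
So $c_r$ depends linearly on $r$, and it vanishes on any stable leaf on which $r$ vanishes.

## 4. Attractors and orbit counts

Let $A$ be a minimal set of $\mathcal F^u$, and let $O$ be the union of the stable leaves meeting $A$. Every box meeting $A$ lies in $O$, because $A$ contains an unstable plaque of that box. By contraction, $O$ is therefore exactly the set of points whose forward orbits converge to $A$, and it is open.

Distinct minimal sets have disjoint basins. Since $M$ is covered by finitely many boxes, there are finitely many minimal sets $A_1,\dots,A_\ell$, with basins $O_1,\dots,O_\ell$. Put
$$Z=M\setminus(O_1\cup\dots\cup O_\ell).$$
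This is a compact, possibly empty, union of stable leaves, and $\overline{O_j}\subset O_j\cup Z$.

**Lemma 3.** *For every open u-arc $I$ there is $j$ with the following property. For every open s-arc $J$ meeting $A_j$, the forward orbit of some point of $I$ meets $J$. In particular, every stable leaf in $O_j$ meets $I$. If $I\subset O_i$, then $j=i$.*

*Proof.* Let $\Omega$ be the set of limits $\lim\varphi^{t_n}p_n$, where $t_n\to\infty$ and the $p_n$ lie in some compact subset of $I$. It is nonempty and invariant.

Let $q=\lim\varphi^{t_n}p_n$ and $q'\in W^u_\eta(q)$. Then $q'=\lim q_n'$ with $q_n'\in W^u_\eta(\varphi^{t_n}p_n)$. By (3), the points $\varphi^{-t_n}q'_n$ eventually lie in a slightly larger compact subset of $I$. So $q'\in\Omega$. Thus $\Omega$ is a union of unstable leaves, and $\overline\Omega$ contains some $A_j$.

Let $o\in J\cap A_j$. There are arbitrarily large $t$ and points $q$ arbitrarily near $o$ with $W^u_\eta(q)\subset\varphi^tI$. Such an arc crosses the stable plaque of $o$ near $o$. The orbit of the crossing point meets $J$ within a short time. The remaining assertions follow. ∎

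A *unit arc* is a u-arc of diameter at most $2\eta$. By uniform continuity there is an integer $N\ge2$ such that $\varphi^1$ maps every unit arc into a union of $N$ unit arcs. We fix $N$.

Fix $j$, a point $o\in A_j$, and a short compact s-arc $J$ with $o$ in its interior. For a u-arc $I$ put
$$E(I)=\{(p,t)\in I\times[0,\infty):\varphi^tp\in J\}.$$

**Lemma 4.** *(a) If $I$ is compact, $E(I)$ has at most $C_IN^T$ elements with $t\le T$.*

*(b) There are $T_1,T_2$ such that, for every $n$, the set $E(W^u_\eta(o))$ has at least $2^n$ elements with $t\le nT_2+T_1$.*

*Proof.* (a) For a unit arc $I'$, the set $I'\times[0,1]$ splits into a bounded number of pieces, each of which the flow maps injectively into a small unstable plaque. Such a plaque meets $J$ at most once. Now cover $\varphi^nI$ by $O(N^n)$ unit arcs and sum over $n\le T$.

(b) For $p\in A_j$, Lemma 3 gives a point of $W^u_{\eta/4}(p)$ whose forward orbit meets the interior of $J$. By the product structure this persists for nearby $p$, with nearly the same time. By compactness, the time can be bounded by some $T_1$ for all $p\in A_j$.

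By (3), there is $T_2$ with $\varphi^{T_2}W^u_{\eta/4}(p)\supset W^u_\eta(\varphi^{T_2}p)$ for all $p$. The latter arc contains two disjoint arcs $W^u_{\eta/4}(p')$ and $W^u_{\eta/4}(p'')$, with $p'=\varphi^{T_2}p$ and $d(p',p'')=\eta/2$. Iterate $n$ times. ∎

## 5. Expanding forms

Let $r$ be tame. A *form with rate $r$* is a family $\mu$ of Radon measures, one on each leaf of $W^u$, with the following property. Whenever $H:I\to I'$ is a stable holonomy between open u-arcs, along a continuous family of stable paths $\gamma_p$ from $p$ to $Hp$, we have
$$\int_{I'}f\,d\mu=\int_I f(Hp)\,e^{c_r(\gamma_p)}\,d\mu(p)\qquad(f\in C_c(I')).\tag{5}$$
It suffices to check (5) for holonomies within small balls, since these generate all holonomy germs. Taking $H=\varphi^t$ gives $(\varphi^t)^*\mu=e^{S_tr}\mu$, the integrated version of $\mathcal L_X\alpha=r\alpha$.

A form is *expanding* if its rate is positive and it gives positive mass to every open u-arc.

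Fix a finite union $K$ of compact u-arcs whose interiors meet every stable leaf. Put $\|\mu\|=\int f_0\,d\mu$, where $f_0\ge1_K$ is a fixed continuous compactly supported function on the leaves of $W^u$ meeting $K$.

When discussing convergence, we keep all rates in a finite-dimensional space. Forms then *converge* if their rates converge and their measures converge vaguely on the leaves meeting $K$. This topology is metrizable. By (5) and a partition of unity, it implies vague convergence on every leaf.

**Lemma 5.** *Let $\mu$ be a form with rate $r$.*

*(a) Unit arcs have measure at most $C\|\mu\|$, with $C$ uniform for bounded rates. A sequence of forms with bounded rates and norms has a convergent subsequence.*

*(b) If the support of $\mu$ meets $O_j$, it contains $O_j$. If it meets every $O_j$, every open u-arc has positive mass.*

*(c) If $r>0$, then $\mu$ has no atoms.*

*(d) If $\mu$ is supported in $Z$ and $r>\log N$ on $Z$, then $\mu=0$.*

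*Proof.* (a) By compactness, every unit arc splits into boundedly many pieces that are carried into $K$ along stable paths crossing boundedly many boxes. The cocycle is bounded on these paths, so (5) gives the estimate. Vague compactness gives the subsequence, and (5) passes to the limit.

(b) By (5), the support is a union of stable leaves. Apply Lemma 3.

(c) An atom at $p$ gives atoms of mass $e^{S_tr(p)}\mu(\{p\})\to\infty$ along its orbit. This contradicts (a).

(d) Let $m<\infty$ be the supremum of the masses of unit arcs. For every unit arc $I$,
$$e^{\min_Zr}\mu(I)\le\mu(\varphi^1I)\le Nm .$$
Taking the supremum over $I$ gives $m=0$. ∎

Call nonnegative tame functions $(a_1,\dots,a_\ell,b)$ *admissible* if:

* $\operatorname{supp}a_j\subset O_j$ for each $j$;
* $b=0$ on $A_1\cup\dots\cup A_\ell$;
* at every point of $M$, either $b>\log N$ or some $a_j>0$.

In particular, $a_j>0$ on $A_j$ and $b>\log N$ on $Z$. Admissible tuples form a convex set.

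They exist by Proposition 2. First choose $b$ supported off $\bigcup A_j$ with $b>\log N$ on $Z$. Then choose $a_j$ supported in $O_j$ and positive on the compact set $O_j\cap\{b\le\log N\}$.

**Proposition 6.** *For every admissible tuple there are $s_1,\dots,s_\ell>0$ and forms $\mu_1,\dots,\mu_\ell$, all with rate $r=\sum_is_ia_i+b$, such that*
$$O_j\subset\operatorname{supp}\mu_j\subset\overline{O_j}.$$
*In particular, $\sum_j\mu_j$ is an expanding form.*

*Proof.* Fix $j$, write $a=a_j$ and $O=O_j$, and take $o$, $J$ and $E(\cdot)$ as in Lemma 4. For this proof, enlarge $K$ to contain $W^u_\eta(o)$. All orbit segments counted by $E(\cdot)$ lie in $O$. At each point of $\overline O$, either $a>0$ or $b>\log N$.

**Step 1: the critical exponent.** For large $s$ we have $sa+b>\log N$ on $\overline O$. By Lemma 4(a), the series
$$\sum_{(p,t)\in E(I)}e^{-S_t(sa+b)(p)}$$
then converges for every compact u-arc $I$. Consequently,
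$$\sum_{(p,t)\in E(I),\ S_ta(p)\le R}e^{-S_tb(p)}<\infty\qquad\text{for every }R.\tag{6}$$
Since $b=0$ on $A_j$, Lemma 4(b) shows that the series over $E(K)$ diverges for small $s>0$. Its abscissa of convergence $s_*$ therefore lies in $(0,\infty)$.

Following Patterson, we choose an increasing function $k:[0,\infty)\to[1,\infty)$. Let $\log k$ be continuous, with slope $1/n$ on $[R_{n-1},R_n]$, where $R_0=0$. Take $R_n\ge R_{n-1}+1$ so large that the terms with $S_ta(p)\in(R_{n-1},R_n]$ contribute at least $1$ to
$$\sum_{(p,t)\in E(K)}k(S_ta(p))\,e^{-S_t(s_*a+b)(p)}.$$
This is possible by (6) and the divergence of the original series at $s_*-1/n$. The function $k$ is subexponential, and $k(R+v)/k(R)\to1$ as $R\to\infty$, uniformly for bounded $v$.

For $s\in(s_*,s_*+1]$, define on each leaf of $W^u$ the measure
$$m_s=\sum_{(p,t):\ t\ge0,\ \varphi^tp\in J}k(S_ta(p))\,e^{-S_t(sa+b)(p)}\,\delta_p .$$
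Then $m_s(K)$ is finite and tends to $\infty$ as $s\downarrow s_*$.

**Step 2: behavior under holonomy.** Let $H:I\to I'$ be a holonomy between compact u-arcs in a small ball. Write $Hp=\varphi^{\sigma(p)}p^*$, where $p^*$ is joined to $p$ by a short s-arc $J_p$. We match $(p,t)$ with $(Hp,t-\sigma(p))$. The two orbit segments end at $\varphi^tp$ and $\varphi^tp^*$.

Call $(p,t)$ and its match *exceptional* if $\varphi^tJ_p$ contains an endpoint $e$ of $J$. Then $\varphi^{-t}e$ lies in $D=\bigcup_{p\in I}J_p$. This is a compact subset of a box, and $(x,y)$ is injective on it. So for each endpoint $e$, the possible times $t$ are uniformly separated, and each determines $p$. Since $s_*a+b$ has a positive minimum on $\overline O$ and $k$ is subexponential, the exceptional terms have total weight bounded independently of $s$.

For a non-exceptional pair, $\varphi^tp\in J$ if and only if $\varphi^tp^*\in J$. For $r'=a$ and for $r'=b$, formula (2) gives
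$$S_{t-\sigma(p)}r'(Hp)=S_tr'(p)-c_{r'}(p,Hp)+c_{r'}(\varphi^tJ_p).$$
The last term tends to $0$ uniformly as $t\to\infty$.

Fix $\varepsilon>0$. If $S_ta(p)>R$ with $R$ large, then $t$ is large. The weight of $(Hp,t-\sigma(p))$ then equals the weight of $(p,t)$ times $e^{c_{sa+b}(p,Hp)}$, up to a factor between $e^{-\varepsilon}$ and $e^\varepsilon$. By (6), the remaining terms of $E(I)$ and $E(I')$ have bounded total weight.

So there is $C_\varepsilon$, independent of $s$, such that for every Borel function $0\le f\le1$ on $I'$,
$$\int_{I'}f\,dm_s\le e^\varepsilon\int_I f(Hp)\,e^{c_{sa+b}(p,Hp)}\,dm_s(p)+C_\varepsilon .\tag{7}$$
The same inequality holds with the two integrals exchanged.

**Step 3: the limit.** Every compact u-arc $I$ is a finite union of arcs that are carried into $K$ by compositions of such holonomies. By (7), the ratio $m_s(I)/m_s(K)$ stays bounded as $s\downarrow s_*$.

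Take a sequence $s\downarrow s_*$ and a nonprincipal ultrafilter on it. For $f$ continuous and compactly supported on a leaf of $W^u$, define
$$\int f\,d\mu_j=\lim\frac1{m_s(K)}\int f\,dm_s$$
along the ultrafilter. This is a nonzero family of Radon measures supported in $\overline O$. Since $m_s(K)\to\infty$, the constants $C_\varepsilon$ disappear in the limit. So (7) gives (5) with rate $s_*a+b$.

By Lemma 5(d), the support of $\mu_j$ meets $O$. By Lemma 5(b), it contains $O$.

Set $s_j=s_*$. For $i\ne j$, the function $a_i$ vanishes on $\overline{O_j}$, which is a union of stable leaves. By (4), its cocycle vanishes there too. Hence $\mu_j$ also has rate $r$. Finally, $r>0$ by admissibility, so $\sum_j\mu_j$ is expanding by Lemma 5(b). ∎

## 6. From forms to smooth flows

Let $V$ be a closed $C^1$ three-manifold. A *$C^1$ flow* on $V$ is a flow that is $C^1$ as a map $\mathbb R\times V\to V$. Its generator need only be continuous.

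Call such a flow *hyperbolic* if it has no fixed points and its normal bundle splits continuously into two invariant lines, one exponentially expanded and one exponentially contracted. Let $\mathcal H(V)$ be the space of these flows, with the $C^1$ topology on $[0,1]\times V$. The next lemma uses Hart's averaging argument [Har].

**Lemma 7.** *Let $V$ be smooth.*

*(a) Every $\psi\in\mathcal H(V)$ is $C^1$ conjugate to the flow of a $C^1$ Anosov vector field.*

*(b) The path components of $\mathcal H(V)$ are open.*

*(c) Smooth Anosov vector fields whose flows lie in one path component of $\mathcal H(V)$ are joined by a path of smooth Anosov vector fields.*

*Proof.* Embed $V$ in a Euclidean space, with smooth tubular retraction $\Pi$. Put
$$\bar\psi_\varepsilon=\frac1\varepsilon\int_0^\varepsilon\psi^t\,dt,\qquad Q_\varepsilon=\Pi\circ\bar\psi_\varepsilon,\qquad Q_0=\mathrm{id}.$$
The map $Q_\varepsilon$ depends continuously, in the $C^1$ topology, on $(\varepsilon,\psi)$. So it is a diffeomorphism for small $\varepsilon$, locally uniformly in $\psi$.

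The generator $Y_\varepsilon$ of $Q_\varepsilon\psi^tQ_\varepsilon^{-1}$ satisfies
$$Y_\varepsilon(Q_\varepsilon p)=D\Pi_{\bar\psi_\varepsilon(p)}\Big(\frac{\psi^\varepsilon p-p}{\varepsilon}\Big).$$
Hence $Y_\varepsilon$ is $C^1$, and it depends $C^1$-continuously on $(\varepsilon,\psi)$ for $\varepsilon>0$. It is Anosov by (Q1). This proves (a).

The conjugations join $\psi$ to the flow of $Y_\varepsilon$ in $\mathcal H(V)$. For $\psi'$ near $\psi$, the corresponding fields are $C^1$-close, so the segment between them consists of Anosov fields. This proves (b).

For (c), apply the construction with one small $\varepsilon$ to the whole path. If $\psi$ has a $C^1$ generator $X$, then
$$\frac{\psi^\varepsilon-\mathrm{id}}\varepsilon=\frac1\varepsilon\int_0^\varepsilon X\circ\psi^t\,dt,$$
so $Y_\varepsilon\to X$ in $C^1$ as $\varepsilon\to0$. We obtain a path of $C^1$ Anosov fields with the given endpoints. By openness it can be approximated by a path of smooth Anosov fields with the same endpoints. ∎

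Now let $\mu$ be an expanding form for $\varphi$, with rate $r$. Let $\nu$ be an expanding form for the reversed flow, with rate $r'$.

For a small box, choose a u-arc $I$, in a larger box, that crosses all its stable plaques. Let $\hat p\in I$ be the point on the plaque of $p$. Let $\xi(p)$ be the $\mu$-mass of the initial segment of $I$ ending at $\hat p$, and put $u(p)=c_r(\hat p,p)$. Since $\mu$ has full support and no atoms, $\xi$ is a continuous strictly monotone function of $x$.

On the overlap of two boxes, (5) gives
$$|d\xi'/d\xi|=e^{u-u'}.\tag{8}$$
So the changes of coordinate are $C^1$. In the same way, $\nu$ gives a coordinate $\zeta$ replacing $y$.

A *clock* is a finite cover by small boxes $U$, with continuous functions $\tau_U:U\to\mathbb R$, such that:

* each $\tau_U$ has a continuous positive derivative along the flow;
* each difference $\tau_U-\tau_{U'}$ is locally a $C^1$ function of $(\xi,\zeta)$.

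**Lemma 8.** *Clocks exist. For any clock, the charts $(\xi,\zeta,\tau_U)$ form a $C^1$ atlas on $M$. In this atlas, translation in $\tau$ is a hyperbolic $C^1$ flow, and it is a time change of $\varphi$.*

*Proof.* Choose finitely many small boxes $B_i$, compact sub-boxes $B_i'\subset B_i$, and functions
$$r_i=\rho_i(\xi,\zeta)\,\beta_i(t)\ge0$$
supported in the interior of $B_i'$. We require that $\rho_i$ is smooth, $\beta_i$ is continuous with integral $1$, and $\sum r_i>0$ on $M$.

On $B_i$ put $w_i=\rho_i(\xi,\zeta)\int_{-\infty}^t\beta_i$. Outside $B_i'$, the function $w_i$ is locally either $0$ or $\rho_i(\xi,\zeta)$. Cover $M$ by finitely many boxes $U$ such that, for every $i$, either $U\subset B_i$ or $U\cap B'_i=\varnothing$. Put
$$\tau_U=\sum_{i:\,U\subset B_i}w_i .$$
Its derivative along the flow is $\sum_ir_i>0$. A term survives in $\tau_U-\tau_{U'}$ only if $U\cap U'$ misses $B_i'$. So this is a clock.

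For any clock, the transition maps locally have the form
$$(\xi,\zeta,\tau)\mapsto\big(f_1(\xi),\,f_2(\zeta),\,\tau+f_3(\xi,\zeta)\big)$$
with $C^1$ entries. Translation in $\tau$ is therefore a $C^1$ flow, and it is a time change of $\varphi$ with speed bounded above and below.

The normal lines spanned by $\partial_\xi$ and $\partial_\zeta$ are invariant. By (8), $e^u|d\xi|$ is a globally defined continuous norm on the first line. Flowing for $\varphi$-time $t$ multiplies this norm by $e^{S_tr}$. The corresponding norm on the second line is multiplied by $e^{-S_tr'}$. Since $r,r'>0$, the flow is hyperbolic. ∎

**Proof of Theorem A.** Make the time change of Section 3. Proposition 6, applied to $\varphi$ and to its reverse, gives $\mu$ and $\nu$. By Lemma 8, a time change of $\varphi$ is a hyperbolic $C^1$ flow for some $C^1$ structure on $M$. Choose a compatible smooth structure, and call the resulting manifold $V$.

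By Lemma 7(a), this flow is conjugate to the flow of a $C^1$ Anosov field on $V$. Approximate that field by a smooth one, $Y$. By (Q1), $Y$ is Anosov and there is an orbit equivalence $g:M\to V$ from $\varphi$ to $Y$.

By (Q2), there is a diffeomorphism $F:M\to V$ isotopic to $g$. Then $F^*Y$ is the required vector field, and $F^{-1}g$ is the required orbit equivalence. ∎

## 7. Uniqueness up to deformation

A *marked flow* is a triple $(V,\psi,g)$, where $\psi\in\mathcal H(V)$ and $g:M\to V$ is a homeomorphism. Two marked flows $(V,\psi,g)$ and $(V',\psi',g')$ are *equivalent* if there is a $C^1$ diffeomorphism $F:V\to V'$ such that $Fg$ is isotopic to $g'$ and $F\psi F^{-1}$ lies in the path component of $\psi'$.

Lemma 8 associates a marked flow, with $g=\mathrm{id}$, to a pair $(\mu,\nu)$ and a clock.

**Lemma 9.** *Its equivalence class $[\mu,\nu]$ is independent of the clock and is locally constant in $(\mu,\nu)$.*

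*Proof.* Consider atlases $(\kappa_i^n)$ and $(\kappa_i)$ as in Lemma 8, on one finite cover $(U_i)$. Suppose that $\kappa_i^n\to\kappa_i$ locally uniformly, and that the transition maps converge locally in $C^1$. We first show that the marked flows are equivalent for large $n$.

Let $V$ be $M$ with a smooth structure compatible with $(\kappa_i)$. Embed it in a Euclidean space, with retraction $\Pi$. Choose smooth compactly supported functions $\chi_i\ge0$ on $\kappa_i(U_i)$ with $\sum\chi_i\circ\kappa_i>0$. For large $n$, a degree argument shows that $\kappa_i^n$ maps a fixed compact subset of $U_i$ over $\operatorname{supp}\chi_i$. So we can define $e_n:M\to V$ by
$$e_n(p)=\Pi\left(\frac{\sum_i\chi_i(\kappa_i^np)\;\kappa_i^{-1}(\kappa_i^np)}{\sum_i\chi_i(\kappa_i^np)}\right).$$

The maps $e_n\circ(\kappa_j^n)^{-1}$ are fixed $C^1$ expressions in the transition maps. They therefore converge locally in $C^1$ to $\kappa_j^{-1}$. So for large $n$, the map $e_n$ is a local diffeomorphism for the $n$-th atlas, and it is uniformly close to the identity. Being a covering homotopic to the identity, it is a diffeomorphism. It is isotopic to the identity by (Q2).

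The flows carried to $V$ by $e_n$ are translations in the parametrizations $e_n\circ(\kappa^n_j)^{-1}$. Hence they converge in $\mathcal H(V)$ to the limit flow. Lemma 7(b) proves the assertion.

Two clocks for the same forms can be restricted to a common cover and interpolated linearly. By the assertion, the class is constant along the interpolation.

Finally, let $(\mu_n,\nu_n)\to(\mu,\nu)$, with all forms expanding. The limits have no atoms, so the coordinates $\xi_n,\zeta_n$ converge uniformly. By (8), their transition maps converge in $C^1$. For large $n$, use the same $\rho_i,\beta_i$ in Lemma 8 to construct the clocks. The resulting atlases converge as required. ∎

**Lemma 10.** *Let $\mu,\mu'$ be forms with rates $r,r'$, whose supports meet $O_j$. Then $r'>r$ cannot hold everywhere on $A_j$.*

*Proof.* Suppose $r'\ge r+3\varepsilon$ on $A_j$ for some $\varepsilon>0$. Using (3), choose $\eta'\le\eta$ so that $r$ and $r'$ oscillate by less than $\varepsilon$ on every arc $\varphi^{-t}W^u_{\eta'}(q)$ with $t\ge0$.

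The function $q\mapsto\mu(W^u_{\eta'}(q))$ is lower semicontinuous by (5), and positive on $A_j$ by Lemma 5(b). So it is at least some $m>0$ on $A_j$.

For $p\in A_j$ put $I_T(p)=\varphi^{-T}W^u_{\eta'}(\varphi^Tp)$. By (5) and Lemma 5(a),
$$\mu(I_T(p))\ge m\,e^{-S_Tr(p)-\varepsilon T},\qquad \mu'(I_T(p))\le C\,e^{-S_Tr'(p)+\varepsilon T}.$$
Thus $\mu'(I_T(p))\le(C/m)\,e^{-\varepsilon T}\mu(I_T(p))$.

Cover a nondegenerate compact u-arc $I\subset A_j$ by such intervals, with multiplicity at most two. For large $T$ they lie in a fixed larger compact arc. Summing and letting $T\to\infty$ gives $\mu'(I)=0$. This contradicts Lemma 5(b). ∎

**Proof of Theorem B.** Let $\varphi$ be the flow of $X_0$. The function $1$ is already bi-tame for it, because it has strong stable and unstable foliations. Put $g_0=\mathrm{id}$ and $g_1=g$, so that $g_i$ is an orbit equivalence from $\varphi$ to $X_i$.

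**Step 1: the forms of a smooth model.** Fix $i\in\{0,1\}$, and write $g_i\varphi^tp=X_i^{v(p,t)}g_ip$. Replace $g_i$ by
$$p\mapsto X_i^{\bar v(p)}g_ip,\qquad \bar v(p)=\int_0^1v(p,t)\,dt .$$
The new time change has the continuous positive derivative $w(p)=v(p,1)$ along orbits. The new map is isotopic to the old one. Indeed, using $\lambda\bar v$ for $\lambda\in[0,1]$ gives convex combinations of the two time changes, and these are increasing.

Every Hölder function $f$ is tame for $X_i$, since the integral (4) converges exponentially. Its *pullback* $(f\circ g_i)\,w$ is then tame for $\varphi$, with the pulled-back cocycle.

Average a smooth metric over a long time interval of the flow of $X_i$. For the resulting metric, the infinitesimal expansion rate $f_i$ of the strong unstable bundle is positive and Hölder. Consider the seminorm that agrees with this metric on the strong unstable bundle and vanishes on the weak stable bundle. By (Q3), it has the form $e^u|d\xi|$ in $C^1$ foliation charts, with $u$ continuous. Along stable plaques, $u(q)-u(p)$ is the cocycle of $f_i$.

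Pulling back the measures $e^u|d\xi|$ by $g_i$ gives an expanding form $\mu^i$ for $\varphi$, whose rate is the pullback of $f_i$. Define $\nu^i$ symmetrically. The smooth flow-box times of $X_i$, composed with $g_i$, form a clock. Therefore
$$[\mu^i,\nu^i]\ \text{ is the class of }\ (M,X_i,g_i).\tag{9}$$

Each attractor of $X_i$ is a closed union of unstable leaves, so it contains some $g_i(A_j)$. Since it has a dense forward orbit, it equals $g_i(A_j)$. By (Q3), the set $g_i(Z)$ has zero volume. It is a union of stable leaves, so Fubini's theorem in $C^1$ foliation charts shows that $\mu^i$ gives no mass to $Z$.

**Step 2: stretching the transit region.** Choose a smooth partition of unity subordinate to the sets $g_i(O_1),\dots,g_i(O_\ell)$ and $M\setminus\bigcup_jg_i(A_j)$. Multiply it by $f_i$ and pull back. This writes the rate of $\mu^i$ as a sum $\sum_ja_j^i+\tilde b^i$ of nonnegative tame functions, where $\operatorname{supp}a^i_j\subset O_j$ and $\tilde b^i$ vanishes near $\bigcup A_j$.

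The function
$$G(p)=\int_0^\infty\tilde b^i(\varphi^tp)\,dt$$
is finite off $Z$, and there $c_{\tilde b^i}(p,q)=G(p)-G(q)$ by (4). Since $Z$ has no mass, $e^{-\kappa G}\mu^i$ is an expanding form for every $\kappa\ge0$, with rate
$$\sum_ja^i_j+(1+\kappa)\tilde b^i .$$
It depends continuously on $\kappa$, by dominated convergence.

Where all the $a_j^i$ vanish, $\tilde b^i$ equals the rate of $\mu^i$, which has a positive lower bound. So for large $\kappa$ the tuple $(a^i_1,\dots,a^i_\ell,b^i)$, with $b^i=(1+\kappa)\tilde b^i$, is admissible. Fix such a $\kappa$ and put $\hat\mu^i=e^{-\kappa G}\mu^i$.

**Step 3: connecting the stretched forms.** Interpolate linearly between the two admissible tuples, obtaining $(a_j^\lambda,b^\lambda)$ for $\lambda\in[0,1]$. For each $j$, fix a nonzero continuous function $\phi_j\ge0$ compactly supported in an open u-arc in $A_j$.

Let $\mathcal K$ be the set of triples $(\lambda,s,\mu)$, with $\lambda\in[0,1]$ and $s\in(0,\infty)^\ell$, such that
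$$\mu\text{ is a form with rate }\sum_js_ja_j^\lambda+b^\lambda,\qquad \int \phi_j\,d\mu=1\quad\text{for all }j.$$
All these forms are expanding, by Lemma 5(b).

*The fibers over $\lambda$ are nonempty and convex.* To see that they are nonempty, rescale the forms $\mu_j$ of Proposition 6 and add them. On $A_j$ the rate is $s_ja_j^\lambda$, so Lemma 10 shows that $\lambda$ determines $s$. For a fixed rate, the conditions on $\mu$ are convex.

*The set $\mathcal K$ is compact.* Comparing with $\hat\mu^0$ by Lemma 10 gives
$$\frac{\min_{A_j}a_j^0}{\max_{A_j}a_j^\lambda}\le s_j\le\frac{\max_{A_j}a_j^0}{\min_{A_j}a_j^\lambda}.$$
So $s$ stays in a compact subset of $(0,\infty)^\ell$.

Suppose $\|\mu_n\|\to\infty$ along a sequence in $\mathcal K$. By Lemma 5(a), a subsequence of $\mu_n/\|\mu_n\|$ converges to a form of norm one that integrates every $\phi_j$ to zero. By Lemma 5(b), this form is supported in $Z$. Its rate exceeds $\log N$ on $Z$, which contradicts Lemma 5(d). So the norms are bounded, and Lemma 5(a) gives compactness.

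A compact metric space that maps continuously onto $[0,1]$ with connected fibers is connected. Hence $\mathcal K$ is connected. By Lemma 10, the forms in the fiber over $i\in\{0,1\}$ have the same rate as $\hat\mu^i$. They are therefore joined to $\hat\mu^i$ by segments of expanding forms.

**Step 4: conclusion.** By Steps 2 and 3, the forms $\mu^0$ and $\mu^1$ lie in a connected set of expanding forms whose rates span a finite-dimensional space. Applying the argument to the reversed flow gives the same for $\nu^0$ and $\nu^1$. By Lemma 9,
$$[\mu^0,\nu^0]=[\mu^1,\nu^0]=[\mu^1,\nu^1].$$

By (9), there is a $C^1$ diffeomorphism $F_0$, isotopic to $g$, that conjugates the flow of $X_0$ into the path component of the flow of $X_1$ in $\mathcal H(M)$. By (Q2), the given diffeomorphism $F$ is $C^1$ isotopic to $F_0$, so it has the same property. Lemma 7(c) now joins $F_*X_0$ to $X_1$ through smooth Anosov vector fields. ∎
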